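# The abelian sandpile model on percolation clusters and other unimodular random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the tail of the avalanche size in the abelian sandpile model on every ergodic unimodular random graph of bounded degree on which two independent random walks meet only finitely often. This class contains the infinite clusters of supercritical percolation on $\mathbb Z^d$, $d\ge5$, and on nonamenable Cayley graphs. Given the graph, the probability of at least $n$ topplings is $(\kappa+o(1))n^{-1/2}$, where $\kappa$ is non-random and $o(1)$ tends to zero in probability. The proof rests on (1) asymptotics for the size of waves in terms of the capacity of loop-erased random walk, obtained without heat kernel bounds; (2) an encoding of waves by paths, which shows that the waves following a large wave are typically of bounded size.

## 1. Introduction

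In the abelian sandpile model, grains are added one at a time to the vertices of a graph, and a vertex holding too many grains topples onto its neighbours. Physicists introduced it as an example of self-organized criticality [3, 9]: avalanche sizes follow a power law although no parameter is tuned. For mathematicians, much of its interest comes from its ties to spanning trees and random walks; see the survey [14].

On the regular tree, Dhar and Majumdar [10] found that the probability of an avalanche of size at least $n$ decays like $n^{-1/2}$. The same mean-field exponent was predicted for $\mathbb Z^d$ with $d\ge5$ [23]. After bounds by Bhupatiraju, Hanson and Járai [6], Hutchcroft [12] proved this order of decay, up to constants. His hypothesis is that the return probabilities of simple random walk satisfy $\sum_k k\sup_x p_k(x,x)<\infty$.

The supremum over $x$ is an obstacle on *random graphs*. An infinite percolation cluster of $\mathbb Z^d$ with $p<1$ contains arbitrarily long chains of vertices of degree two, so the hypothesis fails in every dimension. Járai, Ruszel and Saada [15] obtained bounds of order $n^{-1/2}$ on supercritical Galton–Watson trees, under moment conditions. As far as we know, the exponent has not been determined for the supercritical clusters of $\mathbb Z^d$ in any dimension.

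Here we determine it for $d\ge5$, together with the constant in front. We only use that the graph is unimodular and ergodic, that its degrees are bounded by some $D$, and that two independent walks on it meet finitely often. Let $\mu_G$ be the stationary sandpile measure on a realization $G$, and let $S$ be the number of topplings caused by a grain added at the root. Theorem 7.1 states that
$$\sqrt n\;\mu_G(S\ge n)\longrightarrow\kappa=\frac1D\sqrt{\frac2{\pi\beta}}\qquad\text{in probability.}$$
In particular, the limit does not depend on the shape of the graph near the root.

The central quantity is $\beta$, the capacity that a loop-erased walk gains per unit of time. We split an avalanche into waves [13]. Given a path in the spanning tree of a wave, the law of the size of the wave is asymptotically determined by the capacity of the path. We then show that a large wave leaves many barriers along this path, and that these stop the later waves.

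Several ideas come from earlier work. Cut times were used for loop-erased walk by Lawler [17], and the approximate additivity of capacities over branches by Peres and Revelle [22]. Our green vertices are the ghost field of percolation theory [1]. Burning in stages appears in [16]. Closest to Section 6 is the work of Bou-Rabee [7] on $\mathbb Z^2$, where a wave is followed along a spanning tree of the preceding wave.

Section 2 collects definitions and known facts, and Section 3 introduces $\beta$. Sections 4 and 5 treat the sizes of waves, first on a fixed graph and then on average over the graph. Section 6 deals with successive waves. The results are combined in Section 7.

## 2. Abelian sandpile model on a unimodular random graph

### 2.1 Random graphs and random walks

All graphs are infinite, connected and simple, with degrees at most $D$. The ball $B(x,r)$ has at most $D^{r+1}$ vertices. A random rooted graph $(G,o)$ is *unimodular* if
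$$\mathbb E\sum_xf(G,o,x)=\mathbb E\sum_xf(G,x,o)$$
for every isomorphism-invariant measurable $f\ge0$. It is *ergodic* if events that do not depend on the root have probability $0$ or $1$. We assume both properties throughout.

Our random walk moves to each neighbour with probability $1/D$ and otherwise stays put, so its transition matrix $P$ is symmetric. We write $P_x,E_x$ for its law on a given graph, and $P(\omega)$ for the probability of a finite trajectory $\omega$. The symbols $\mathbb P,\mathbb E$ also average over $G$. Let $g_U(x,y)$ be the expected number of visits to $y$ before leaving $U$, and let $g$ be the Green function of the whole graph.

For the two-sided walk $(X_j)_{j\in\mathbb Z}$ with $X_0=o$, the graph and trajectory seen from $X_j$ form a stationary, reversible and ergodic sequence [2, Section 4]. Likewise, by unimodularity and the symmetry of $P$, the law of a walk indexed by a tree does not depend on which index is placed at $o$.

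Let $X,Y$ be independent walks from $o$. Our standing assumption is:

**(I)** *Almost surely, $X_a=Y_b$ for only finitely many pairs $a,b\ge0$.*

It implies transience, and it says that
$$\delta(s):=\mathbb P(X_a=Y_b\text{ for some }a,b\ge0\text{ with }a+b\ge s)\longrightarrow0\qquad(s\to\infty).$$

Let $\mathrm{LE}$ denote chronological loop-erasure, and put $\Lambda_k=\mathrm{LE}(X[0,k])$. We often identify a path with its set of vertices. For a self-avoiding path $\gamma=(\gamma_0,\dots,\gamma_\ell)$ in $U$, one has [18, Chapter 9]
$$w_U(\gamma):=\sum_{\omega\subset U:\ \mathrm{LE}(\omega)=\gamma}P(\omega)=D^{-\ell}\det\big(g_U(x,y)\big)_{x,y\in\gamma}.\tag{2.1}$$
We write $w(\gamma)$ when $U$ is the whole graph.

For finite $K$ put $e_K(y)=P_y(X[1,\infty)\cap K=\emptyset)$ and
$$\operatorname{cap}(K)=\sum_{y\in K}e_K(y),\qquad \operatorname{cap}_k(K)=\sum_{y\in K}P_y(X[1,k]\cap K=\emptyset).$$
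The capacity is increasing, subadditive and at most $|K|$. Moreover $\operatorname{cap}_k(K)$ decreases to $\operatorname{cap}(K)$.

### 2.2 Topplings, recurrent configurations and stationary measure

Let $U$ be finite. A configuration $\eta:U\to\{0,1,\dots\}$ is *stable* if $\eta(x)<\deg x$ for all $x$. An unstable vertex may *topple*, sending one grain to each neighbour; grains leaving $U$ are lost. A stable $\eta$ is *recurrent* if there is no nonempty $F\subset U$ in which every $x$ has more than $\eta(x)$ neighbours in $F$. Restrictions of recurrent configurations are recurrent.

Let $\mathcal R_U$ be the set of recurrent configurations and $\mu_U$ the uniform measure on it. We use the following facts [9, 14].

* No sequence of legal topplings topples a vertex more often than a complete stabilization does.
* $|\mathcal R_U|=\det\Delta_U$, where $\Delta_U$ is the restriction of the Laplacian $D(I-P)$ to $U$.
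* Adding a fixed collection of grains and stabilizing permutes $\mathcal R_U$.
* (Dhar's formula.) Under $\mu_U$, a grain added at $x$ causes on average $g_U(x,y)/D$ topplings at $y$.

Jacobi's identity and (2.1) give, for a self-avoiding path $\gamma\subset V$,
$$|\mathcal R_{V\setminus\gamma}|/|\mathcal R_V|=w_V(\gamma)/D.\tag{2.2}$$

On a transient unimodular random graph of bounded degree, every tree of the wired uniform spanning forest has one end almost surely [2, Theorem 7.2]. On any graph with this one-end property, $\mu_V$ converges weakly to a measure $\mu_G$ as $V\uparrow G$ [16]. Limits in $V$ are taken along balls centred at $o$.

When a grain is added at $o$, we write $Av$ for the set of vertices that topple and $S$ for the total number of topplings. The events $\{S\ge n\}$ and $\{|Av|\ge n\}$ depend on finitely many heights, so their probabilities converge as $V\uparrow G$.

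### 2.3 Burning and spanning forests

For a stable $\eta$ and a vertex set $F$, let $\operatorname{cl}(F;\eta,U)$ be the smallest set that contains $F$ and contains every $y\in U$ having at least $\deg y-\eta(y)$ neighbours in it. If $F$ is disjoint from $U$, to *fire* $F$ means to send one grain along each edge from $F$ to $U$ and to stabilize. Exactly the vertices of $\operatorname{cl}(F;\eta,U)\cap U$ then topple, once each.

A *forest on $U$* assigns to each vertex of $U$ a neighbour, its parent, without creating cycles. Following parents leads to a *root* outside $U$; a vertex outside $U$ is its own root.

We recall the burning bijection [21] in its edge-by-edge form [8]. Initially the complement of $U$ is burnt. An untested oriented edge from a burnt to an unburnt vertex is *available*. At each step an available edge $(x,y)$ is tested, chosen by a rule that may depend on the earlier tests and their outcomes. If it is the $(\deg y-\eta(y))$-th tested edge into $y$, then $y$ burns and gets parent $x$.

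For recurrent $\eta$ all of $U$ burns. Knowing the resulting forest, one can replay the tests and recover $\eta$. By the matrix-tree theorem, every rule thus gives a bijection from $\mathcal R_U$ to the forests on $U$. The uniform forest can also be sampled by Wilson's algorithm [24].

**Lemma 2.1.** *Let $\eta$ have law $\mu_U$.*

*(a) If $F_1\subset\dots\subset F_r$ are disjoint from $U$, the sets $\operatorname{cl}(F_j;\eta,U)$ have the same joint law as the sets of vertices with root in $F_j$ in the uniform forest.*

*(b) Let $F$ be disjoint from $U$, let $B$ be a vertex set and $y\in U\cap B$. The probability that $y$ lies in $\operatorname{cl}(F;\eta,U)$ but not in $\operatorname{cl}(F\cap B;\eta,U\cap B)$ is at most the probability that a walk from $y$ visits $F$ at or after its first exit from $B$.*

*Proof.* For (a), first exhaust the available edges leaving $F_1$ and its descendants, then do the same for $F_2$, and so on.

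For (b), first exhaust the available edges inside $B$ that leave $F$ and its descendants. This burns $\operatorname{cl}(F\cap B;\eta,U\cap B)$. A vertex burns in this stage exactly when its forest path lies in $B$ and ends in $F$. By Wilson's algorithm, for $y$ this has at least the probability that a walk from $y$ exits $U$ through $F$ without having left $B$. Subtract this from the probability of exiting $U$ through $F$. ∎

For $K\subset V$, let $T_K^V$ be the set of vertices with root in $K$ in the uniform forest on $V\setminus K$. As $V\uparrow G$ it converges locally in law to the set $T_K$ attached to $K$ by Wilson's algorithm rooted at $K$ and at infinity [5]. Write $T_x=T_{\{x\}}$. On a transient graph whose wired forest has one-ended trees, $T_x$ is almost surely finite [19, Proposition 3.1].

For $0\le m<1$, define $T_K^m$ in the same way, using walks that are killed with probability $m$ before each step. Writing $\mathbf P,\mathbf E$ for the forest on a given graph, put
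$$p_h^m(K)=\mathbf E\,e^{-h|T_K^m|},\qquad p_h=p_h^0.$$

### 2.4 Waves

Add a grain at $o$ to $\eta\in\mathcal R_V$. As long as $o$ is unstable, topple it once and then stabilize $V\setminus\{o\}$. The set toppled in the $j$-th round is the *wave* $W_j$.

Each wave starts with height $\deg o$ at $o$ and some configuration $\xi_j$ on $V\setminus\{o\}$. The map $(\eta,j)\mapsto\xi_j$ is a bijection from the set of all waves of all $\eta\in\mathcal R_V$ onto $\mathcal R_{V\setminus\{o\}}$ [13, 6]. The configuration $\xi=\xi_j$ determines the rest of the avalanche, and
$$W_j=W(\xi):=\operatorname{cl}(\{o\};\xi,V\setminus\{o\}).$$
By (2.2) and Lemma 2.1(a), the expected number of waves of size at least $x$ converges, as $V\uparrow G$, to
$$\nu(x):=\frac{g(o,o)}D\,\mathbf P(|T_o|\ge x).\tag{2.3}$$

Let $g^m$ be the Green function of the killed walk, and set
$$N_m(h)=\frac{g^m(o,o)}D\big(1-p_h^m(\{o\})\big),\qquad N=N_0.$$
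By Wilson's algorithm and the determinant formula (2.1), applied to the killed walk, the probability that a given path $\gamma$ from $o$ belongs to the tree of $o$ is
$$g^m(o,o)^{-1}\sum_k(1-m)^kP_o(\Lambda_k=\gamma).$$
Given this event, $T_o^m$ has the law of $T_\gamma^m$. The tree contains $|T_o^m|$ paths from $o$. Hence
$$N_m'(h)=\frac1D\sum_{k\ge0}(1-m)^kE_o\,p_h^m(\Lambda_k),\qquad N_m(0+)=0.\tag{2.4}$$

## 3. The capacity of loop-erased paths

Call $j$ a *cut time* of the two-sided walk if $X_a\ne X_b$ whenever $a\le j\le b$ and $a<b$. In that case $\mathrm{LE}(X[a,b])$ is the concatenation of $\mathrm{LE}(X[a,j])$ and $\mathrm{LE}(X[j,b])$.

**Proposition 3.1.** *Cut times have positive density. There is a constant $\beta>0$ such that $\operatorname{cap}(\Lambda_k)/k\to\beta$ almost surely and in $L^1$.*

*Proof.* By (I), among the pairs with $X_a=Y_b$ there is one maximizing $a+b$. So for some fixed $(a,b)$, with positive probability $X_a=Y_b$ and the two walks continued from there meet only at their starting times. The Markov property and stationarity give $\theta:=\mathbb P(0\text{ is a cut time})>0$. By ergodicity, cut times have density $\theta$.

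Concatenate the loop-erasures between successive cut times to form a two-sided path $\Gamma$. The array $\operatorname{cap}(\Gamma\cap X[a,b))$ is stationary and subadditive, so by Kingman's theorem $\operatorname{cap}(\Gamma\cap X[0,k))/k$ converges to a constant $\beta$. The sets $\Lambda_k$ and $\Gamma\cap X[0,k)$ agree between the first and last cut times in $[0,k]$. They therefore differ in $o(k)$ vertices, and the convergence follows.

For positivity, decompose a walk $Y$ according to its last visit to $K$. The symmetry of $P$ gives
$$\sum_{y\in K}P_y(Y[s,\infty)\cap K=\emptyset)=\sum_{j<s}\sum_{y,z\in K}P^j(y,z)e_K(z)\le s\operatorname{cap}(K).$$
Take $K=\Lambda_k$ and keep only the distinct vertices $y=X_j$ with $j\in[0,k]$ a cut time. A walk from $X_j$ meets the two-sided trajectory at or after time $s$ with averaged probability at most $2\delta(s)$. Hence $s\beta\ge\theta-2\delta(s)$, which is positive for large $s$. ∎

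We need the same law of large numbers for several branches. A *$b$-branch tree* is a finite rooted tree $\mathbb T$, written as a union of $b$ edge-disjoint oriented paths, possibly of length zero. Let $|\mathbb T|$ be its number of edges. Run a walk indexed by $\mathbb T$ from $o$, and let $\Lambda_{\mathbb T}$ be the union of the loop-erasures of the $b$ branches.

**Lemma 3.2.** *Fix $b$. As $\ell,R\to\infty$, uniformly over $b$-branch trees with $|\mathbb T|\le\ell$ and over $k\ge R$,*
$$\mathbb E\big|\operatorname{cap}_k(\Lambda_{\mathbb T})-\beta|\mathbb T|\big|=o(\ell).$$

The proof is in the Appendix.

## 4. Wave sizes: uniform estimates

In this section the graph is fixed.

**Lemma 4.1.** *The sets $T_K^V$ and $T_K^m$ are stochastically dominated by $T_K$. Moreover*
$$0\le p_h(K)-p_h(K\cup\{y\})\le1-p_h(\{y\}).\tag{4.1}$$

*Proof.* Work in a large finite set and use the cycle-popping form of Wilson's algorithm. Killing, or shrinking the domain, replaces some arrows in the stacks by arrows to a cemetery. Every cycle popped in the modified stacks can be popped in the original ones. A path of arrows that then leads to $K$ is never popped afterwards. This gives the domination, which passes to the limit.

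Next, colour each vertex green independently with probability $1-e^{-h}$. Then $p_h(K)$ is the probability that $T_K$ has no green vertex. Run Wilson's algorithm rooted at infinity from the green vertices. It agrees with the algorithm rooted at $K$ and infinity until a walk visits $K$. So $p_h(K)$ is the probability that none of these walks visits $K$, and (4.1) follows. ∎

For $m>0$ let $M_s(K)=\mathbf E|T_K^m|^s$. Write one factor $|T^m_K|$ as $\sum_x1\{x\in T_K^m\}$, start Wilson's algorithm at $x$, and reverse that walk. This gives
$$M_s(K)=\sum_{k\ge0}(1-m)^k\sum_{y\in K}E_y\Big[1\{X[1,k]\cap K=\emptyset\}\,M_{s-1}\big(K\cup\mathrm{LE}(X_k,\dots,X_0)\big)\Big].\tag{4.2}$$
By induction,
$$m^{2s}M_s(K)\le C_s(1+m|K|)^s.\tag{4.3}$$

**Lemma 4.2.** *There is an absolute constant $C$ such that $p_h(K)\le C(\sqrt h\operatorname{cap}(K))^{-3/2}$.*

*Proof.* By (4.2), $M_1(K)=\sum_k(1-m)^k\operatorname{cap}_k(K)$, which lies between $\operatorname{cap}(K)/m$ and $|K|/m$. As a sum of hitting probabilities, $M_1$ is subadditive. Therefore
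$$M_2(K)\le\sum_k(1-m)^k\operatorname{cap}_k(K)\Big(M_1(K)+\frac km\Big)\le M_1(K)^2+\frac{M_1(K)}{m^2},$$
where the last step uses that $\operatorname{cap}_k$ decreases in $k$. Chebyshev's inequality and Lemma 4.1 give
$$p_h(K)\le\exp\Big(-\frac{h\operatorname{cap}(K)}{2m}\Big)+\frac4{m\operatorname{cap}(K)}.$$
Put $\lambda=\sqrt h\operatorname{cap}(K)$. If $\lambda h<1$, the choice $m=\sqrt{\lambda h}$ gives the bound $e^{-\sqrt\lambda/2}+4\lambda^{-3/2}$. Otherwise $p_h(K)\le e^{-h|K|}\le e^{-\sqrt\lambda}$. ∎

The terms $p_h(\Lambda_k)$ in (2.4) are not monotone in $k$, because a late loop can erase the path. We therefore compare them with a function of the whole trajectory. Let $\operatorname{past}(K)$ be the set of vertices whose path to infinity in the wired forest meets $K$, and put
$$q_h(K)=\mathbf E\,e^{-h|\operatorname{past}(K)|}.$$
This decreases in $K$.

**Lemma 4.3.** *For every finite self-avoiding path $\gamma$,*
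$$\sum_{\omega:\ \mathrm{LE}(\omega)=\gamma}P(\omega)\,q_h(\omega)=w(\gamma)\,p_h(\gamma).$$

*Proof.* Fix a finite $V\supset\gamma$ and a set of green vertices in $V$. We count the forests on $V\setminus\gamma$ in which every green vertex has its root outside $V$.

Classify them by the union $\Sigma$ of the forest paths from the green vertices. Each possible $\Sigma$ is disjoint from $\gamma$ and, by (2.2), has $|\mathcal R_{V\setminus\Sigma}|\,w_{V\setminus\Sigma}(\gamma)/D$ completions. Also, $|\mathcal R_{V\setminus\Sigma}|/|\mathcal R_V|$ is the probability of $\Sigma$ in the uniform forest on $V$. Hence, with $\Sigma$ sampled from that forest,
$$w_V(\gamma)\,\mathbf P(T_\gamma^V\text{ has no green vertex})=\sum_{\omega\subset V:\ \mathrm{LE}(\omega)=\gamma}P(\omega)\,\mathbf P(\Sigma\cap\omega=\emptyset).$$
The event $\Sigma\cap\omega=\emptyset$ says that the past of $\omega$ has no green vertex. Average over green sets of density $1-e^{-h}$ and let $V\uparrow G$. The limit is justified by dominated convergence, since the events that either set has a given finite size are local. ∎

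## 5. Wave sizes: annealed estimates

Put $\psi(z)=(\sqrt{1+2\beta z}-1)/\beta$, so that $\psi'=1/(1+\beta\psi)$.

**Lemma 5.1.** *Let $z>0$. If $m\to0$ and $mk\to\tau\in(0,\infty)$, then $p_{zm^2}^m(\Lambda_k)\to e^{-\beta\tau\psi(z)}$ in probability.*

*Proof.* The function $F(z,a)=e^{-a\psi(z)}$ is the Laplace transform of an inverse Gaussian law. It is analytic near $z=0$, so this law is determined by its moments $\varphi_s(a)$. Since $-\partial_zF(z,a)=a\int_0^\infty e^{-u}F(z,a+\beta u)\,du$, we have
$$\varphi_0=1,\qquad\varphi_s(a)=a\int_0^\infty e^{-u}\varphi_{s-1}(a+\beta u)\,du.\tag{5.1}$$

We claim that for all $s,b,L$, uniformly over $b$-branch trees with $|\mathbb T|\le L/m$,
$$\mathbb E\big|m^{2s}M_s(\Lambda_{\mathbb T})-\varphi_s(\beta m|\mathbb T|)\big|\longrightarrow0\qquad(m\to0).\tag{5.2}$$
We use induction on $s$, simultaneously for all $b$ and $L$. The case $s=0$ is trivial.

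In (4.2) with $K=\Lambda_{\mathbb T}$, replace $m^{2s-2}M_{s-1}(\cdots)$ by $\varphi_{s-1}(\beta m(|\mathbb T|+k))$. To bound the error, drop the indicator and sum over all indices of $\mathbb T$ instead of over $y\in\Lambda_{\mathbb T}$. Each term then concerns a $(b+1)$-branch tree with $|\mathbb T|+k$ edges. The mean error is thus at most
$$m^2(|\mathbb T|+1)\sum_k(1-m)^k\varepsilon_m(k),$$
where $\varepsilon_m(k)$ is the largest error at order $s-1$ for such trees. By the induction hypothesis, $\varepsilon_m(k)\to0$ uniformly for bounded $mk$. By (4.3), $\varepsilon_m(k)\le C(1+mk)^{s-1}$. So the mean error tends to zero.

What remains is
$$m\sum_k(1-m)^k\;m\operatorname{cap}_k(\Lambda_{\mathbb T})\;\varphi_{s-1}(\beta m(|\mathbb T|+k)).$$
The terms with $k\le m^{-1/2}$ are negligible. In the others, Lemma 3.2 allows us to replace $m\operatorname{cap}_k(\Lambda_{\mathbb T})$ by $\beta m|\mathbb T|$. We obtain a Riemann sum for (5.1), which proves (5.2).

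Now take $b=1$. Every sequence of values of $m$ has a subsequence along which all the moments in (5.2) converge almost surely. The method of moments concludes the proof. ∎

We next control the large values of $k$ in (2.4). Assumption (I) gives no integrability, so we first discard a small set of starting points.

**Lemma 5.2.** *There are events $\mathcal G$, depending on $(G,o)$ and of probability arbitrarily close to one, such that for all $L\ge2$*
$$\limsup_{h\to0}\sqrt h\sum_{k\ge L/\sqrt h}\mathbb E\big[1_{\mathcal G}\,p_h(\Lambda_k)\big]\le CL^{-1/4}.\tag{5.3}$$

*Proof. Step 1: good vertices.* Let $\Gamma(a)$ be the shortest initial segment of $\mathrm{LE}(X[0,\infty))$ with capacity at least $a$. Let $\sigma(a)$ be the time of the last visit to its endpoint.

If $\gamma$ is a possible value of $\Gamma(a)$, with endpoint $x$, and $\mathrm{LE}(\omega)=\gamma$, then $X[0,\sigma(a)]=\omega$ has probability $P(\omega)e_\gamma(x)$. Lemmas 4.3 and 4.2 therefore give, for every starting vertex $v$,
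$$E_v\,q_h(X[0,\sigma(a)])=E_v\,p_h(\Gamma(a))\le C(a\sqrt h)^{-3/2}.\tag{5.4}$$
For a cut time $j\ge0$, we have $\sigma(a)\le j$ if $\operatorname{cap}(\Lambda_j)\ge a$, and $\Lambda_j\subset\Gamma(a)$ otherwise. By Proposition 3.1, almost surely $\sigma(\beta s/2)\le s$ for all large $s$.

Call $v$ *good* if $P_v(\sigma(\beta s/2)\le s)\ge3/4$ for all $s\ge s_0$, and let $\mathcal G=\{o\text{ is good}\}$. Then $\mathbb P(\mathcal G)\to1$ as $s_0\to\infty$; we assume $\mathbb P(\mathcal G)>1/2$. By (5.4) and Markov's inequality, for good $v$ and $s\ge s_0$,
$$P_v\big(q_h(X[0,s])\le C(s\sqrt h)^{-3/2}\big)\ge\tfrac12.\tag{5.5}$$

*Step 2: the bound for $q_h$.* Put $r=h^{-1/2}$, and let $\tau_n$ be the time of the $n$-th visit to a good vertex. Reversing the walk gives
$$\sum_{k\ge Lr}\mathbb E[1_{\mathcal G}\,q_h(X[0,k])]=\sum_{n\ge1}\mathbb E\big[q_h(X[0,\tau_n]);\ \tau_n\ge Lr\big].$$
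By the ergodic theorem, the terms with $n\le Lr/2$ contribute $o(r)$.

For $n>Lr/2$ put $\lambda=n/r$, $j=\lceil\lambda^{1/6}\rceil$ and $s=\lfloor(n-1)/j\rfloor$. For small $h$ we have $s\ge s_0$. Apply (5.5) at the stopping times $\tau_1,\tau_{s+1},\dots,\tau_{(j-1)s+1}$. Since $q_h$ is decreasing,
$$\mathbb E\,q_h(X[0,\tau_n])\le2^{-j}+C(s/r)^{-3/2}\le C\lambda^{-5/4}.$$
Summing over $n$ proves (5.3) with $q_h(X[0,k])$ in place of $p_h(\Lambda_k)$.

*Step 3: back to $p_h$.* By Lemma 4.3, the two sums over all $k\ge0$ are equal, and by Step 2 they are finite for small $h$. So it suffices to show
$$\sum_{k<Lr}\mathbb E[1_{\mathcal G}\,q_h(X[0,k])]\le\sum_{j<Lr}\mathbb E[1_{\mathcal G}\,p_h(\Lambda_j)]+o(r).\tag{5.6}$$
Fix $\varepsilon>0$. For $\varepsilon r\le j<Lr$, put $k=j+\lceil2\varepsilon r\rceil$ and $a=\beta(j+\varepsilon r)$, and let $j'$ be the last cut time not exceeding $j$. With probability tending to one, uniformly in $j$, we have $j'\ge0$, $\sigma(a)\le k$ and $\Lambda_{j'}\subset\Gamma(a)$. On this event, (4.1) gives
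$$p_h(\Gamma(a))\le p_h(\Lambda_j)+\sum_{j'<i\le j}\big(1-p_h(\{X_i\})\big).$$
The law of the last sum does not depend on $j$, and the sum tends to zero because the sets $T_x$ are finite. The equality in (5.4) now yields
$$\mathbb E[1_{\mathcal G}\,q_h(X[0,k])]\le\mathbb E[1_{\mathcal G}\,p_h(\Lambda_j)]+o(1).$$
At most $3\varepsilon r+2$ values of $k<Lr$ are not covered. Letting $\varepsilon\to0$ proves (5.6). ∎

From now on $\mathcal G$ is any one of these events, and $\kappa=D^{-1}\sqrt{2/(\pi\beta)}$.

**Theorem 5.3.** *As $h\to0$ and $x\to\infty$, respectively,*
$$\mathbb E\big[1_{\mathcal G}\,|h^{-1/2}N(h)-\kappa\sqrt\pi|\big]\to0,\qquad\mathbb E\big[1_{\mathcal G}\,|\sqrt x\,\nu(x)-\kappa|\big]\to0.$$

*Proof.* Fix $z>0$ and put $m=\sqrt{h/z}$. By Lemma 4.1, (2.4) and Lemma 5.1,
$$\frac{N(h)}m\ge\frac{N_m(zm^2)}m=\frac1D\int_0^zm\sum_k(1-m)^kE_o\,p_{um^2}^m(\Lambda_k)\,du\longrightarrow\frac1D\int_0^z\frac{du}{1+\beta\psi(u)}=\frac{\psi(z)}D$$
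in $L^1$. As $z\to\infty$ we have $\psi(z)/(D\sqrt z)\to\kappa\sqrt\pi$. So the negative part of $h^{-1/2}N(h)-\kappa\sqrt\pi$ tends to zero in $L^1$.

Conversely, let $k\sqrt h\to\tau$. Use $p_h\le p_h^m$ and Lemma 5.1, and then let $z\to\infty$. This gives
$$\limsup\mathbb E[1_{\mathcal G}\,p_h(\Lambda_k)]\le\mathbb P(\mathcal G)\,e^{-\tau\sqrt{2\beta}}.$$
Together with (2.4) and Lemma 5.2, it implies
$$\limsup_{h\to0}\sqrt h\;\mathbb E[1_{\mathcal G}N'(h)]\le\frac{\mathbb P(\mathcal G)}{D\sqrt{2\beta}}.$$
Integrating in $h$ gives $\limsup h^{-1/2}\mathbb E[1_{\mathcal G}N(h)]\le\mathbb P(\mathcal G)\kappa\sqrt\pi$. The first statement follows.

Every sequence $x\to\infty$ now has a subsequence along which, almost surely on $\mathcal G$ and for all rational $z>0$,
$$z\int_0^\infty e^{-zu}\sqrt x\,\nu(xu)\,du=\sqrt x\,N(z/x)\longrightarrow\kappa\sqrt{\pi z}=z\int_0^\infty e^{-zu}\kappa u^{-1/2}\,du.$$
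The continuity theorem for Laplace transforms and the monotonicity of $\nu$ give $\sqrt x\,\nu(x)\to\kappa$ along this subsequence. Uniform integrability follows from $\nu(x)\le2N(1/x)$. ∎

## 6. Successive waves

### 6.1 An encoding of waves by paths

Fix $R\ge0$ and $A=B(o,R)\subset V$. For $\xi\in\mathcal R_{V\setminus\{o\}}$, write $W=W(\xi)$ and let $\xi'$ be the configuration after this wave. If $l(z)$ is the number of neighbours of $z$ outside $W$, then $\xi'(z)=\xi(z)-l(z)$ on $W\setminus\{o\}$. Put
$$\Omega_R(\xi)=\operatorname{cl}(A;\xi',V\setminus\{o\}).$$
Any later wave that starts from a configuration equal to $\xi'$ outside $A$ is contained in $\Omega_R(\xi)$.

Fix an ordering of the oriented edges and a set of *marked* oriented edges. We burn $W$ from $o$. The burnt set $H$ is initially $\{o\}$, only edges from $H$ to $W\setminus H$ are available, and tests are decided as in Section 2.3. By the definition of $W$, some edge is available until $H=W$.

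Let $c(z)$ be the number of edges into $z$ tested so far, and set
$$\Omega(H)=\operatorname{cl}\big(A;\xi',(V\setminus W)\cup(H\setminus\{o\})\big).$$
Call $z\in W\setminus H$ *pressed* if it has more than $l(z)+c(z)$ neighbours in $\Omega(H)$. At each step, test the first edge in the first nonempty class among:

1. available unmarked edges;
2. available edges into pressed vertices;
3. all available edges.

This produces a spanning tree of $W$. To $\xi$ and $x\in W$ we associate the tree path $\gamma$ from $o$ to $x$ and the restriction $\zeta$ of $\xi$ to $U:=V\setminus\gamma$.

**Lemma 6.1.** *We have $\zeta\in\mathcal R_U$ and $W=\operatorname{cl}(\gamma;\zeta,U)$. The map $(\xi,x)\mapsto(\gamma,\zeta)$ is injective.*

*Proof.* The first two claims follow from the definitions, since $o\in\gamma\subset W$.

Given $(\gamma,\zeta)$, we know $x$ and $W$, and we replay the burning. At each step $\xi$ is known off $\gamma$. It is also known at the burnt vertices of $\gamma\setminus\{o\}$, from the number of tests they received. This determines $\Omega(H)$, and hence the next edge. A test into a vertex off $\gamma$ is decided by $\zeta$. A test into $\gamma_i$ succeeds exactly when the edge is $(\gamma_{i-1},\gamma_i)$. At the end, $\xi$ is known everywhere. ∎

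### 6.2 Barriers

Consider any self-avoiding path $\gamma$ from $o$ in $V$ and any $\zeta\in\mathcal R_U$, where $U=V\setminus\gamma$. Put $W=\operatorname{cl}(\gamma;\zeta,U)$, and let $\zeta'$ be obtained from $\zeta$ by firing $\gamma$. If $(\gamma,\zeta)$ comes from $\xi$, then $\zeta'$ is the restriction of $\xi'$.

For $i\ge1$ write $\gamma_{<i}=\{\gamma_0,\dots,\gamma_{i-1}\}$ and define
$$C_i=\operatorname{cl}(\gamma_{<i};\zeta,U),\qquad C_i'=\operatorname{cl}(\gamma_{<i};\zeta',U),\qquad C_i''=\operatorname{cl}(\gamma_{<i}\cup(A\setminus\gamma);\zeta',U).$$
Let $r_i,r_i',r_i''$ be the numbers of neighbours of $\gamma_i$ in these three sets. Fix $\rho\ge1$, and put $B_*=B(o,R+\rho)$ and $B_i=B(\gamma_i,\rho)$. We assume that no edge inside $B_*$ is marked.

**Definition 6.2.** The index $i$ is a *barrier* if:

* **(B1)** $\gamma\cap B_*\subset\gamma_{<i}$ and $A\cap W\subset\operatorname{cl}(\gamma\cap B_*;\zeta,U\cap B_*)$;
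* **(B2)** every neighbour of $\gamma_i$ in $C_i$ lies in $\operatorname{cl}(\gamma_{<i}\cap B_i;\zeta,U\cap B_i)$;
* **(B3)** $(\gamma_{i-1},\gamma_i)$ is marked, and no other oriented edge inside $B_i$ is;
* **(B4)** $r_i''<r_i+l(\gamma_i)$.

**Lemma 6.3.** *If $(\gamma,\zeta)$ is the image of $(\xi,x)$ and $i$ is a barrier, then $\Omega_R(\xi)\subset C_i''$.*

*Proof.* Consider the moment when $(\gamma_{i-1},\gamma_i)$ is selected. Then $H\cap\gamma=\gamma_{<i}$. Since this edge is marked, no unmarked edge is available.

The closures in (B1) and (B2) can be burnt from $\gamma_{<i}$ through unmarked edges, so they are contained in $H$. Hence $A\cap W\subset H$ and $c(\gamma_i)\ge r_i-1$. We also have $\Omega(H)\subset C_i''$. By (B4), $\gamma_i$ is therefore not pressed. So the edge was selected from class 3, and class 2 is empty.

Since $\Omega(H)\cap W\subset H$, a pressed vertex $z$ would have more than $c(z)$ neighbours in $H$, and some edge into it would be available. Thus no vertex is pressed. For each $z\in W\setminus H$, the number of neighbours in $\Omega(H)$ is then at most
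$$l(z)+c(z)<l(z)+\deg z-\xi(z)=\deg z-\xi'(z).$$
It follows that $\Omega_R(\xi)=\Omega(H)\subset C_i''$. ∎

Now let $\zeta$ have law $\mu_U$, and mark each oriented edge not inside $B_*$ independently with probability $1/2$. Let $b(\gamma)$ be the limit superior, as $V\uparrow G$, of the probability that there is no barrier $i$ with $C_i''\subset B(o,M)$.

**Lemma 6.4.** *For all $R$ and $\varepsilon>0$ there are $\rho$ and $M$ such that $\limsup_{k\to\infty}\mathbb E\,b(\Lambda_k)\le\varepsilon$.*

*Proof.* Let $\gamma=\Lambda_k$. We look for a barrier among the first $t\le k$ steps of the walk, choosing first $\rho$, then $t$, then $M$. Every bound below on a probability given $(G,X)$ is independent of $V$, and the averaged bounds are uniform in $k\ge t$.

*Step 1: capacity.* Let $\sigma$ be the last cut time not exceeding $t$. With probability tending to one as $t\to\infty$, we have $\sigma\ge t-\sqrt t$. Then $\Lambda_\sigma$ is an initial segment of $\gamma$, and the rest of $\gamma$ lies in $X(\sigma,\infty)$.

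Let $I$ be the set of indices $i\ge1$ in this segment for which $\gamma\cap B_*\subset\gamma_{<i}$. By transience, the last condition excludes a tight number of indices. For $j\le t-2\sqrt t$, a walk from $X_j$ meets $X[t-\sqrt t,\infty)$ with averaged probability at most $\delta(\sqrt t)$. Therefore, in probability,
$$\sum_{i\in I}e_\gamma(\gamma_i)\ge\operatorname{cap}(\Lambda_\sigma)-o(t)=\beta t-o(t).\tag{6.1}$$

*Step 2: condition (B4).* Condition on $(G,X)$. Both $\zeta$ and $\zeta'$ are uniform, so $r_i$ and $r_i'$ have the same mean. By Lemma 2.1(a), the mean of $l(\gamma_i)$ is at least $D\,e_\gamma(\gamma_i)$.

By the same lemma, each of the three sums $\sum_Ir_i$, $\sum_Ir_i'$ and $\sum_Il(\gamma_i)$ is distributed as a sum, over $i\in I$ and $y\sim\gamma_i$, of indicators depending on the root of $y$ in a uniform forest. By Wilson's algorithm, the covariance of two such indicators is at most the probability that independent walks from the two vertices meet. Walks from $X_j$ and $X_{j'}$ meet with averaged probability at most $\delta(|j-j'|)$. So each conditional variance has mean at most
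$$D^4\sum_{0\le j,j'\le t}\delta(|j-j'|)=o(t^2).$$

To compare $r_i''$ with $r_i'$, first fire $\gamma_{<i}$ in $\zeta'$, and then add $D$ grains at each vertex of $A\setminus\gamma$ and stabilize. Every vertex of $C_i''\cap U$ topples in one of the two stages. So $r_i''-r_i'\ge0$ is at most the number of grains that $\gamma_i$ receives in the second stage. By Dhar's formula, that number has mean
$$D\sum_{a\in A\setminus\gamma}P_a(\text{the walk exits }U\text{ at }\gamma_i).$$
Hence $\sum_I(r_i''-r_i')$ has mean at most $D|A|$.

Combining these estimates with (6.1), we get
$$\sum_{i\in I}\big(r_i+l(\gamma_i)-r_i''\big)\ge D\beta t/2$$
with probability tending to one. Each summand is at most $D$, because $C_i\subset W$. So at least $\beta t/2$ indices of $I$ satisfy (B4).

*Step 3: conditions (B1) and (B2).* By Lemma 2.1(b), the second part of (B1) fails with averaged probability at most $D^{2R+1}\delta(\rho)$. Here we compared a walk from $y\in A$ with a walk from $o$ that first goes straight to $y$.

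By the same lemma, (B2) fails at $i$ with probability at most $D\,P_{\gamma_i}(Y[\rho,\infty)\cap\gamma\ne\emptyset)$. The mean number of such $i\in I$ is thus at most $2D\delta(\rho)(t+1)$. Choose $\rho$ so large that
$$\big(D^{2R+1}+16D/\beta\big)\,\delta(\rho)<\varepsilon/4.$$
For large $t$, with probability at least $1-\varepsilon/2$, at least $\beta t/4$ indices of $I$ then satisfy (B1), (B2) and (B4).

*Step 4: condition (B3).* Among these indices, at least $\beta t/(4D^{2\rho+1})$ have disjoint balls $B_i$. For them, the events (B3) are independent, each of probability at least $2^{-D^{\rho+2}}$. So we can fix $t$ such that $I$ contains a barrier with probability at least $1-3\varepsilon/4$.

*Step 5: the size of $C_i''$.* For $i\in I$, the set $C_i''$ is contained in the union of $B(o,t)$ and the set that topples when $2D$ grains are added to $\zeta'$ at every vertex of $U\cap B(o,R+t+1)$. Add these grains one at a time; the configuration stays uniform.

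By Section 2.4 and Lemma 4.1, a grain added at $y$ causes a toppling outside $B(o,M)$ with probability at most $g(y,y)\,\mathbf P(T_y\not\subset B(o,M))$. This bound does not depend on $\gamma$ or $V$, and it tends to zero almost surely as $M\to\infty$. By bounded convergence, a large $M$ makes the remaining error smaller than $\varepsilon/4$. ∎

### 6.3 The remainder of the avalanche

Let $Z(\xi)$ be the total size of the waves that follow $W(\xi)$ in the same avalanche. For a property $E$ of $\xi$, put
$$Q_n(E)=\frac1{\sqrt n}\,\mathbb E\Big[1_{\mathcal G}\limsup_{V\uparrow G}\frac1{|\mathcal R_V|}\sum_{\xi\in E}|W(\xi)|\,1\{|W(\xi)|\le n\}\Big],\qquad Q(E)=\limsup_{n\to\infty}Q_n(E).$$
Both are subadditive in $E$.

**Proposition 6.5.** $Q(Z>M)\to0$ *as* $M\to\infty$.

*Proof.* The sum defining $Q_n$ counts pairs $(\xi,x)$ with $x\in W(\xi)$. Suppose that $\xi\in E$ forces $\zeta$ and the marks into an event whose probability given $\gamma$, for uniform $\zeta$, has limit superior at most $f(\gamma)$.

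Apply Lemma 6.1 and (2.2), and average over the marks. Only finitely many paths have at most $n$ vertices, and the probability that $|W|\le n$ tends to $\mathbf P(|T_\gamma|\le n)\le e\,p_{1/n}(\gamma)$. Hence
$$Q_n(E)\le\frac1{D\sqrt n}\sum_k\mathbb E\big[1_{\mathcal G}\min\{e\,p_{1/n}(\Lambda_k),\,f(\Lambda_k)\}\big].$$
By Lemma 5.2, for every $L\ge2$,
$$Q(E)\le L\limsup_k\mathbb Ef(\Lambda_k)+CL^{-1/4}.\tag{6.2}$$
Lemmas 6.3 and 6.4 now give, for every $R$,
$$\lim_{M\to\infty}Q\big(\Omega_R\not\subset B(o,M)\big)=0.\tag{6.3}$$

Next let $E_K$ be the property that at least $K$ waves occur, starting with $W(\xi)$. Let $u(y)$ be the number of the first $K$ of them that contain $y$, and put $v=K-u\ge0$. Then $v(o)=0$. Heights between waves lie in $[0,D]$, so $\sum_{y\sim x}v(y)\le D(v(x)+1)$ for $x\in V$. Thus $v\le(D+1)^s$ on $B(o,s)$ for large $V$. If $K\ge2(D+1)^s$, then $u\ge K/2$ on this ball.

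Off $\gamma$, the function $u$ is at most the number of topplings caused by firing $\gamma$ in $\zeta$ a total of $K$ times. By Dhar's formula, the mean of that number at $y$ is at most $K\,P_y(\text{the walk visits }\gamma)$. By Markov's inequality, we may take
$$f(\gamma)=2\min_{y\in B(o,s)}P_y(\text{the walk visits }\gamma)\le2P_o(Y[s,\infty)\cap\gamma\ne\emptyset).$$
Since $\mathbb Ef(\Lambda_k)\le2\delta(s)$, inequality (6.2) shows that $Q(E_K)\to0$ as $K\to\infty$.

Given $\varepsilon>0$, choose $K$ with $Q(E_K)<\varepsilon$. By (6.3), choose $0=R_1<R_2<\dots<R_K$ such that
$$Q\big(\Omega_{R_j}\not\subset B(o,R_{j+1}-1)\big)<\varepsilon/K\qquad(j<K).$$
Outside these exceptional properties there are fewer than $K$ waves. By induction, the $j$-th wave after $W(\xi)$ starts from a configuration equal to $\xi'$ outside $B(o,R_j)$, and so lies in $B(o,R_{j+1}-1)$. Hence $Q(Z>KD^{R_K})\le2\varepsilon$. ∎

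## 7. Avalanche sizes

### 7.1 The tail of the avalanche size

**Theorem 7.1.** *Let $(G,o)$ be an ergodic unimodular random graph with degrees at most $D$ that satisfies (I). Let $\beta>0$ be the constant of Proposition 3.1, and let $\kappa=D^{-1}\sqrt{2/(\pi\beta)}$. Then the following limits hold in probability with respect to the law of $(G,o)$.*

1. *The number of topplings and the number of toppled vertices satisfy*
$$\sqrt n\,\mu_G(S\ge n)\to\kappa,\qquad\sqrt n\,\mu_G(|Av|\ge n)\to\kappa.$$
2. *For every $\varepsilon>0$,*
$$\sqrt n\,\mu_G(\text{at least two waves have size}\ge\varepsilon n)\to0.$$

*Proof.* Consider the waves of size at least $x$ that are followed, later in the same avalanche, by another wave of size at least $x$. Let $\Pi(x)$ be the limit superior, as $V\uparrow G$, of their expected number. Separating those larger than $Lx$, we find
$$\sqrt x\;\mathbb E[1_{\mathcal G}\Pi(x)]\le\sqrt x\;\mathbb E[1_{\mathcal G}\,\nu(Lx)]+\sqrt L\;Q_{Lx}(Z\ge x).$$
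By Theorem 5.3 and Proposition 6.5, the limit superior of the right side is at most $\kappa/\sqrt L$. As $L$ is arbitrary,
$$\sqrt x\;\mathbb E[1_{\mathcal G}\Pi(x)]\to0.\tag{7.1}$$

An avalanche has at most one last wave of size at least $n$, and if it has one then $|Av|\ge n$. Therefore
$$\nu(n)-\Pi(n)\le\mu_G(|Av|\ge n)\le\mu_G(S\ge n).$$

Conversely, let $0<\varepsilon<1$. If $S\ge n$, then at least one of the following holds:

* some wave has size at least $(1-\varepsilon)n$;
* two waves have size at least $\varepsilon^3n$;
* the waves smaller than $\varepsilon^3n$ have total size at least $\varepsilon n$.

For the last case we use Markov's inequality and $y\,1\{y<x\}\le2x(1-e^{-y/x})$. This gives
$$\mu_G(S\ge n)\le\nu((1-\varepsilon)n)+\Pi(\varepsilon^3n)+2\varepsilon^2N\big(1/(\varepsilon^3n)\big).$$

Multiply both bounds by $\sqrt n$. By Theorem 5.3 and (7.1), they converge in $L^1$ on $\mathcal G$ to $\kappa$ and to $\kappa(1-\varepsilon)^{-1/2}+2\kappa\sqrt{\pi\varepsilon}$, respectively. Letting $\varepsilon\to0$ and then $\mathbb P(\mathcal G)\to1$ proves the first statement.

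In particular $S<\infty$ almost surely. A finite avalanche is determined by finitely many heights, so the event that the avalanche is finite and has two waves of size at least $\varepsilon n$ is open. By weak convergence, its $\mu_G$-probability is at most $\Pi(\varepsilon n)$. The second statement follows from (7.1). ∎

### 7.2 Percolation clusters

**Corollary 7.2.** *Consider Bernoulli bond percolation with parameter $p>p_c$ on $\mathbb Z^d$ with $d\ge5$, or on a nonamenable Cayley graph. Let $G$ be the cluster of the origin, conditioned to be infinite. Then the conclusions of Theorem 7.1 hold, with a constant $\kappa\in(0,\infty)$ that depends only on $p$ and the ambient graph.*

*Proof.* The cluster has bounded degree and is unimodular [2]. It is ergodic because infinite clusters are indistinguishable [20].

The expected number of intersections of two simple random walks from $o$ is at most a constant times $\sum_k(k+1)p_k(o,o)$, or its continuous-time analogue. On the infinite cluster of $\mathbb Z^d$, the continuous-time return probability is almost surely $O(t^{-d/2})$ [4, Theorem 1]. In the nonamenable case, almost surely $p_k(o,o)\le e^{-ck^{1/3}}$ for some $c>0$ and all large $k$ [11]. In both cases the expectation given $G$ is almost surely finite. Holding times do not affect (I), so (I) holds. ∎

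**Remark 7.3.** On the $d$-regular tree, with $D=d$, the walk has speed $(d-2)/d$. An interior vertex of a path has escape probability $(d-2)^2/(d(d-1))$. Hence $\kappa^2=2(d-1)/(\pi(d-2)^3)$. For $d=3$ this gives $\kappa=2/\sqrt\pi$, as does the exact solution of [10].

**Remark 7.4.** By ergodicity, the event in (I) has probability $0$ or $1$. In view of [5, Theorem 9.2], assumption (I) thus says exactly that the wired uniform spanning forest is disconnected. It cannot simply be dropped, since on $\mathbb Z$ every avalanche is infinite. We have not proved that the convergence in Theorem 7.1 holds almost surely, nor the local form $\mu_G(S=n)\sim\frac\kappa2n^{-3/2}$. Graphs with unbounded degrees are not covered either.

## 8. Appendix: The capacity of a union of branches

*Proof of Lemma 3.2.* Let $\mathbb T_1,\dots,\mathbb T_b$ be the branches and $K_1,\dots,K_b$ their loop-erasures. Re-rooting at the start of $\mathbb T_i$, Proposition 3.1 gives
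$$\mathbb E\big|\operatorname{cap}(K_i)-\beta|\mathbb T_i|\big|=o(\ell).$$

For an index $a\in\mathbb T_i$, let $Y$ be an independent walk from $X_a$. Let $\pi(a,i)$ be the conditional probability of the following event: $Y[0,\infty)$ meets the trace of another branch, or $Y[k,\infty)$ meets the trace of $\mathbb T$. Then
$$\Big|\operatorname{cap}_k(\Lambda_{\mathbb T})-\sum_i\operatorname{cap}(K_i)\Big|\le\sum_i\sum_{a\in\mathbb T_i}\pi(a,i).$$
Indeed, if a vertex $X_a$ lies in exactly one $K_i$, the two escape probabilities differ by at most $\pi(a,i)$. If it lies in several, the corresponding terms $\pi(a,i)$ all equal one.

Two branches share at most one index. So at most $2b^2s$ pairs $(a,i)$ have $a$ at distance less than $s$ from another branch. For any other pair, re-root at $a$. The tree is covered by at most $2b$ geodesics from $a$, and along each of them $X$ is a walk independent of $Y$. Hence $\mathbb E\,\pi(a,i)\le2b(\delta(s)+\delta(R))$.

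The right side above therefore has mean at most
$$2b^2s+2b(\ell+b)\big(\delta(s)+\delta(R)\big).$$
With $s=\lceil\sqrt\ell\rceil$, this is $o(\ell)$. ∎
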